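\documentclass[a4paper,11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\title[Stability of compact quotients]{Stability of compact quotients of homogeneous spaces of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\CC}{\mathcal{C}}
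\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vcd}{vcd}

\begin{document}

\begin{abstract}
Let $H$ be any closed subgroup of a real reductive linear Lie group~$G$, and let $\Gamma$ be a discrete subgroup of~$G$ acting properly discontinuously and cocompactly on~$G/H$. We prove that every small deformation of $\Gamma$ in~$G$ still acts properly discontinuously and cocompactly, by an action smoothly conjugate to the original one. This settles the openness conjecture of Kassel and Tholozan, which was known for standard quotients and in real corank one. The deformed actions are uniformly sharp, with an arbitrarily small loss in the rate. The method also gives a homological criterion for the completeness of closed manifolds locally modelled on~$G/H$. In particular, if $G$ and $H$ are connected and $H$ is unimodular, then no discrete subgroup of $G$ acts properly discontinuously and cocompactly on a nonempty open subset of $G/H$ other than $G/H$ itself.
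\end{abstract}

\maketitle

\section{Introduction}

Consider a real reductive linear Lie group~$G$, a closed subgroup~$H$, and a discrete subgroup $\Gamma$ whose action on $G/H$ is properly discontinuous and cocompact. By the Ehresmann--Thurston principle, homomorphisms $\Gamma\to G$ close to the inclusion are holonomies of geometric structures on the compact quotient $\Gamma\backslash G/H$. If $H$ is compact, these structures are Riemannian, hence complete, and the deformed groups again define compact quotients. If $H$ is noncompact, no Hopf--Rinow theorem is available, and it is not clear that the deformed groups act properly, or even that they are discrete. We show that they always do act properly and are discrete.

\subsection{Small deformations of arbitrary compact quotients}

We give $\Hom(\Gamma,G)$ the topology of pointwise convergence. Our main result is the following.

\begin{theo}\label{main}
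Let $G$ be a real reductive linear Lie group and $H$ any closed subgroup of~$G$. Let $\Gamma$ be a discrete subgroup of $G$ acting properly discontinuously and cocompactly on~$G/H$. Then the inclusion has a neighborhood $\UU\subset\Hom(\Gamma,G)$ such that for every $\varphi\in\UU$,
\begin{enumerate}
\item $\varphi$ is injective and has discrete image;
\item $\varphi(\Gamma)$ acts properly discontinuously and cocompactly on $G/H$;
\item there is a diffeomorphism $f_\varphi$ of $G/H$ with $f_\varphi(\gamma y)=\varphi(\gamma)f_\varphi(y)$ for all $\gamma\in\Gamma$ and $y\in G/H$.
\end{enumerate}
\end{theo}

For reductive $H$, assertions (1) and (2) are Conjecture~1.7 of Kassel and Tholozan~\cite{KT}; see also \cite[\S5]{KK}. The question goes back to Goldman's work on anti-de Sitter $3$-manifolds~\cite{Gol}. The following cases were known.
\begin{itemize}
\item \emph{Standard} quotients, where $\Gamma$ is a uniform lattice in a reductive subgroup $L$ acting properly and cocompactly on $G/H$. After work of Ghys~\cite{Ghy} and Kobayashi~\cite{Ko2}, Kassel \cite[Th.~1.1]{Ka2} treated all $L$ of real rank one; in higher rank one can appeal to superrigidity.
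\item Arbitrary compact quotients of $(G_0\times G_0)/\Delta_{G_0}$, where $G_0$ has real rank one and $\Delta_{G_0}$ is the diagonal: see Gu\'eritaud--Kassel~\cite{GK} and Gu\'eritaud--Guichard--Kassel--Wienhard~\cite{GGKW}.
\item More generally, arbitrary compact quotients when $\mathrm{rank}_\R(G)-\mathrm{rank}_\R(H)=1$, including an analogue for nonreductive $H$: see Kassel--Tholozan \cite[Th.~1.9]{KT}.
\end{itemize}
The last result is the closest to ours. Its proof goes through Anosov representations, which exist only for word hyperbolic groups.

Theorem~\ref{main} makes no assumption on ranks, on the structure of~$\Gamma$, or on~$H$. It applies for instance to all compact quotients of $(G_0\times G_0)/\Delta_{G_0}$ with $G_0$ of any rank, of $\SO(4n,4)/\mathrm{Sp}(n,1)$, and of $\SO(8,8)/\mathrm{Spin}(8,1)$.

Neither of the two remaining hypotheses can be removed. Without cocompactness, the theorem fails for a unipotent cyclic subgroup of $\SL_2(\R)$ and $H=\{1\}$, as the generator is a limit of elliptic elements. Without reductivity of~$G$, it fails for the integer translations in the affine group of the line, as a translation is a limit of affine maps having a fixed point.

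\subsection{A uniform estimate on the Cartan projection}

Assume that $G$ is connected and let $\mu:G\to\aaa^+$ be a Cartan projection (see Section~\ref{prelim}). For $g\in G$, set
$$\delta(g)=\inf_{h\in H}\Vert\mu(g)-\mu(h)\Vert .$$
By the criterion of Benoist~\cite{Ben} and Kobayashi~\cite{Ko1}, a discrete subgroup acts properly on $G/H$ exactly when $\delta$ tends to infinity along it. The sharpness theorem \cite[Th.~1.5]{KT} states that if $\Gamma$ acts properly and cocompactly, then it is finitely generated and $\delta(\gamma)\geq c\,|\gamma|-C$ for some $c,C>0$, where $|\cdot|$ is a word length. We show that any bound of this kind survives deformation with almost the same rate.

\begin{theo}\label{sharp}
In the setting of Theorem~\ref{main}, assume that $G$ is connected. Let $\ell:\Gamma\to[0,+\infty)$ and $C\geq0$ satisfy
$$\ell(\gamma\gamma')\leq\ell(\gamma)+\ell(\gamma')\quad\text{and}\quad\delta(\gamma)\geq\ell(\gamma)-C$$
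for all $\gamma,\gamma'\in\Gamma$. Then for every $\varepsilon>0$ there exist a neighborhood $\UU_\varepsilon\subset\Hom(\Gamma,G)$ of the inclusion and $C_\varepsilon\geq0$ such that
$$\delta(\varphi(\gamma))\geq(1-\varepsilon)\,\ell(\gamma)-C_\varepsilon\qquad\text{for all }\varphi\in\UU_\varepsilon,\ \gamma\in\Gamma .$$
\end{theo}

Take $\ell=c\,|\cdot|$, and note that $\Vert\mu(\varphi(\gamma))\Vert$ is at most a fixed multiple of $|\gamma|$ for $\varphi$ near the inclusion. It follows that all small deformations are sharp with the same constants: $\delta(\varphi(\gamma))\geq c'\Vert\mu(\varphi(\gamma))\Vert-C'$. For standard quotients with $L$ of rank one, this follows from the pointwise estimate on $\mu(\varphi(\gamma))-\mu(\gamma)$ in \cite[Th.~1.4]{Ka2}. That estimate is false for general compact quotients (Remark~\ref{pointwise}).

\subsection{Large deformations and completeness}\label{introcomplete}

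In this subsection $G$ and $H$ are connected. Let $K$ and $K_H$ be maximal compact subgroups of $G$ and~$H$, and set
$$q=\dim K-\dim K_H,\qquad p=\dim(G/H)-q .$$
A \emph{$(G,G/H)$-structure} on a closed connected manifold $M$ is given by a homomorphism $\hol:\pi_1(M)\to G$ and a $\hol$-equivariant local diffeomorphism $\dev:\widetilde M\to G/H$. It is \emph{complete} if $\dev$ is a covering. The map $\dev$ descends to the \emph{holonomy cover} $\widehat M=\ker(\hol)\backslash\widetilde M$.

\begin{theo}\label{complete}
Let $H$ be a closed connected subgroup of a connected real reductive linear Lie group~$G$. Let $M$ be a closed connected manifold with a $(G,G/H)$-structure, and let $\Gamma=\hol(\pi_1(M))$, which is not assumed discrete. The following are equivalent:
\begin{enumerate}
\item $\dev:\widehat M\to G/H$ is a finite covering;
\item $\HH_q(\widehat M;\F_2)\neq0$;
\item the virtual cohomological dimension of $\Gamma$ satisfies $\vcd(\Gamma)\leq p$;
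\item there is a point $y\in\dev(\widehat M)$ such that $\{\gamma\in\Gamma:\gamma y\in B\}$ is finite for every compact $B\subset G/H$.
\end{enumerate}
If $H$ is unimodular, for instance reductive, they are also equivalent to:
\begin{enumerate}
\item[(5)] the points of $G/H$ with a finite nonempty preimage in $\widehat M$ form a set of positive measure.
\end{enumerate}
When these conditions hold, $\Gamma$ is discrete and acts properly discontinuously and cocompactly on~$G/H$.
\end{theo}

The homological criterion allows us to treat deformations of the geometric structure that are not small.

\begin{coro}\label{homotopy}
Let $G$ and $H$ be as in Theorem~\ref{complete}, with $\pi_1(G/H)$ finite. If a closed connected manifold carries one complete $(G,G/H)$-structure, then every $(G,G/H)$-structure on every closed manifold homotopy equivalent to it is complete.
\end{coro}

This applies to the compact quotients of $\SO_0(2n,2)/\mathrm{U}(n,1)$ constructed in~\cite{Ka2}. It also applies to the manifolds $\Gamma\backslash\SL_2(\C)$ studied in~\cite{Ghy}, with $G=\SL_2(\C)\times\SL_2(\C)$.

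\begin{coro}\label{kleinian}
Let $G$ and $H$ be as in Theorem~\ref{complete}, with $H$ unimodular. If a discrete subgroup of $G$ acts properly discontinuously and cocompactly on a nonempty open subset $\Omega$ of $G/H$, then $\Omega=G/H$.
\end{coro}

Unimodularity is needed, as Schottky groups acting on the Riemann sphere show. For $(G_0\times G_0)/\Delta_{G_0}$ with $G_0$ of real rank one, Corollary~\ref{kleinian} is due to Tholozan~\cite{Tho}, who deduced that completeness is a closed condition in that case.

The reductive analogue of the Markus conjecture predicts that for reductive $H$, every $(G,G/H)$-structure on a closed manifold is complete \cite[Rem.~1.8]{KT}. It holds for Lorentzian manifolds of constant curvature, by Klingler~\cite{Kli}. Corollary~\ref{kleinian} proves its ``Kleinian'' case for all $G/H$, but we do not prove the conjecture itself. Our arguments use connectedness in an essential way, and unlike those of~\cite{Ka2} they do not apply over non-Archimedean fields or to noncompact quotients.

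\subsection{Ideas of proofs}

A small deformation $\varphi$ gives an equivariant local diffeomorphism $D_\varphi:G\to G$, close to the identity on a large compact set. The difficulty is to prove that $D_\varphi$ is a proper map.

We study the function $\Vert\mu\circ D_\varphi\Vert$, using a complete $(\Gamma\times H)$-invariant Riemannian metric. The differential of $\Vert\mu\Vert$ is represented by a symmetric matrix of norm one, and conjugation cannot shorten a symmetric matrix (Section~\ref{prelim}). Hence the gradient of our function is bounded below outside its zero set $Z=D_\varphi^{-1}(K)$, and the gradient flow retracts the whole space onto $Z$ (Section~\ref{flow}).

In particular, $Z$ is \emph{connected} when $G$ is. But $Z$ has a compact component near~$K$. So $Z$ is compact, and the gradient bound then makes $D_\varphi$ proper. This proves Theorem~\ref{main} (Section~\ref{deform}).

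In Section~\ref{cartan} we deduce Theorem~\ref{sharp} by a descent argument in the spirit of the proof of sharpness in~\cite{KT}. In Section~\ref{appl} we detect the compactness of $Z$ by homology, or by the degree of an auxiliary map, and obtain Theorem~\ref{complete} and its corollaries.

\section{Polar decompositions and Cartan projections}\label{prelim}

By a real reductive linear Lie group we mean a closed subgroup $G$ of some $\GL_N(\R)$ which has finitely many connected components and is stable under transposition. Up to isomorphism, this includes the groups of real or complex points of reductive algebraic groups. We equip $\M_N(\R)$ with the Euclidean norm $\Vert X\Vert=\tr(X^\top X)^{1/2}$.

\subsection{The radial function}

Let $\g$ be the Lie algebra of~$G$, let $\p$ be the space of symmetric matrices in~$\g$, and let $K=G\cap\mathrm{O}(N)$. The map $(k,P)\mapsto ke^P$ is a diffeomorphism from $K\times\p$ to~$G$. For connected $G$, see \cite[Ch.~I]{Kna}; the general case follows because a power of $g^\top g$ lies in the identity component. For $g=ke^P$, we set
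$$P(g)=P\quad\text{and}\quad r(g)=\Vert P\Vert .$$
The function $r$ is continuous and proper. It vanishes exactly on~$K$ and is smooth elsewhere, and $r(g^{-1})=r(g)$.

\begin{lem}\label{derivative}
For $g\in G\smallsetminus K$ and $X\in\g$,
$$\frac{d}{dt}\Big|_{t=0}\,r(ge^{tX})=\frac{\tr(P(g)X)}{\Vert P(g)\Vert}.$$
\end{lem}

\begin{proof}
Write $P=P(g)$ and $\Sigma_t=(ge^{tX})^\top ge^{tX}$. Then $\Sigma_0=e^{2P}$ and $\dot\Sigma_0=X^\top\Sigma_0+\Sigma_0X$, while $r(ge^{tX})^2=\frac14\tr\big((\log\Sigma_t)^2\big)$. By the formula $\frac{d}{dt}\tr f(\Sigma_t)=\tr(f'(\Sigma_t)\dot\Sigma_t)$, the derivative of $r(ge^{tX})^2$ at $0$ is
$$\tr\big(P\,\Sigma_0^{-1}(X^\top\Sigma_0+\Sigma_0X)\big)=2\tr(PX),$$
since $P$ is symmetric and commutes with $\Sigma_0$.
\end{proof}

The next lemma is a case of a classical inequality of Schur.

\begin{lem}\label{schur}
For $P\in\p$ and $g\in G$, we have $\Vert g^{-1}Pg\Vert\geq\Vert P\Vert$.
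\end{lem}

\begin{proof}
Set $Y=g^{-1}Pg$. By the Cauchy--Schwarz inequality,
$\Vert P\Vert^2=\tr(P^2)=\tr(Y^2)\leq\Vert Y^\top\Vert\,\Vert Y\Vert=\Vert Y\Vert^2$.
\end{proof}

\subsection{Cartan projections}

This subsection is used only in Section~\ref{cartan}. Assume that $G$ is connected. Choose a maximal abelian subspace $\aaa\subset\p$ and a closed Weyl chamber $\aaa^+\subset\aaa$. For $g\in G$, there is a unique $\mu(g)\in\aaa^+$ with $g\in Ke^{\mu(g)}K$. The map $\mu$ is continuous and proper, and $\Vert\mu(g)\Vert=r(g)$. We use the standard inequality
$$\Vert\mu(g_1gg_2)-\mu(g)\Vert\leq r(g_1)+r(g_2)\qquad(g,g_1,g_2\in G),$$
see \cite[Lem.~2.3]{Ka1}. It shows that $r$ is subadditive and that
\begin{equation}\label{upper}
\delta(g_1hg_2)\leq r(g_1)+r(g_2)\qquad\text{for all }h\in H .
\end{equation}
Conversely, equality can be achieved with any prescribed splitting.

\begin{lem}\label{split}
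For $g\in G$ and $0\leq t\leq\delta(g)$, we can write $g=g_1hg_2$ with $h\in H$, $r(g_1)=t$ and $r(g_2)=\delta(g)-t$.
\end{lem}

\begin{proof}
The set $\mu(H)$ is closed, so $\delta(g)=\Vert\mu(g)-\mu(h)\Vert$ for some $h\in H$. Write $\mu(g)-\mu(h)=v_1+v_2$ in $\aaa$, with $\Vert v_1\Vert=t$ and $\Vert v_2\Vert=\delta(g)-t$. There are $k_1,\dots,k_4\in K$ with $g=k_1e^{\mu(g)}k_2$ and $e^{\mu(h)}=k_3hk_4$. As $\aaa$ is abelian, $g=(k_1e^{v_1}k_3)\,h\,(k_4e^{v_2}k_2)$.
\end{proof}

\section{A gradient flow for developing maps}\label{flow}

In this section $\Gamma$ is an abstract countable group and $H$ a closed subgroup of~$G$. Let $Q$ be a manifold with a smooth, proper and cocompact action of $\Gamma\times H$, written $u\mapsto\gamma uh^{-1}$. Fix a compact set $\CC\subset Q$ with $\Gamma\CC H=Q$.

Since the action is proper, it preserves a Riemannian metric~\cite{Pal}. Fix one, with norm $|\cdot|$ and distance~$d$; points in different components are at infinite distance. By cocompactness, all closed balls of some fixed positive radius are compact, so the metric is complete.

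Given $\varphi\in\Hom(\Gamma,G)$, a \emph{$\varphi$-developing map} is a local diffeomorphism $D:Q\to G$ such that
\begin{equation}\label{equiv}
D(\gamma uh^{-1})=\varphi(\gamma)\,D(u)\,h^{-1}\qquad(\gamma\in\Gamma,\ u\in Q,\ h\in H).
\end{equation}
The $\g$-valued $1$-form $\omega=D^{-1}dD$ identifies each tangent space of $Q$ with~$\g$. Therefore
$$c(D)=\min\big\{\Vert\omega(v)\Vert\ :\ u\in\CC,\ v\in T_uQ,\ |v|=1\big\}$$
is positive. This constant depends only on the $1$-jet of $D$ along~$\CC$, but it controls $D$ on the whole of~$Q$.

\begin{prop}\label{retract}
Let $D$ be a $\varphi$-developing map. Then $Z=D^{-1}(K)$, which is a submanifold of dimension $\dim K$, is a deformation retract of~$Q$, and
\begin{equation}\label{distance}
d(u,Z)\leq\frac{r(D(u))}{c(D)}\qquad\text{for all }u\in Q .
\end{equation}
In particular, $D$ is a proper map if $Z$ is compact.
\end{prop}

Set $F=r\circ D$ and $c=c(D)$. The proposition rests on the following lemma.

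\begin{lem}\label{gradient}
We have $|dF|\geq c$ at every point of $Q\smallsetminus Z$.
\end{lem}

\begin{proof}
For $X\in\g$, consider the real $1$-form $\alpha_X=\tr(X\omega)$ on~$Q$. If $u_0\in\CC$, the vector $v\in T_{u_0}Q$ with $\omega(v)=X^\top$ satisfies $|v|\leq\Vert X\Vert/c$ and $\alpha_X(v)=\Vert X\Vert^2$. Thus
$$|\alpha_X|_{u_0}\geq c\,\Vert X\Vert\qquad\text{for all }u_0\in\CC,\ X\in\g .$$
By \eqref{equiv}, the isometry $u\mapsto\gamma uh^{-1}$ pulls $\omega$ back to $h\omega h^{-1}$, hence pulls $\alpha_X$ back to $\alpha_{h^{-1}Xh}$.

Now let $u=\gamma u_0h^{-1}\notin Z$, with $u_0\in\CC$. By Lemma~\ref{derivative}, $dF$ coincides at $u$ with $\alpha_P$ for some $P\in\p$ of norm one. Lemma~\ref{schur} gives
$$|dF|_u=|\alpha_P|_u=|\alpha_{h^{-1}Ph}|_{u_0}\geq c\,\Vert h^{-1}Ph\Vert\geq c.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{retract}]
Let $\Phi_t$ be the local flow on $Q\smallsetminus Z$ of the vector field $-\nabla F/|\nabla F|^2$. Its speed is at most $1/c$, and $F(\Phi_t(u))=F(u)-t$. Up to any time $T<F(u)$, the trajectory of $u$ stays in
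$$\{u'\in Q\ :\ d(u,u')\leq T/c,\ \ F(u')\geq F(u)-T\},$$
which is a compact subset of $Q\smallsetminus Z$ by completeness. Hence $\Phi_t(u)$ is defined for $0\leq t<F(u)$.

For $s\in[0,1)$, set $\Psi_s(u)=\Phi_{sF(u)}(u)$ if $u\notin Z$, and $\Psi_s(u)=u$ if $u\in Z$. Then
\begin{equation}\label{lipschitz}
d\big(\Psi_s(u),\Psi_{s'}(u)\big)\leq|s-s'|\,F(u)/c .
\end{equation}
The map $(s,u)\mapsto\Psi_s(u)$ is smooth where $u\notin Z$, and \eqref{lipschitz} with $s'=0$ shows that it is also continuous where $u\in Z$. By \eqref{lipschitz} and completeness, $\Psi_s$ converges locally uniformly, as $s\to1$, to a map $\Psi_1$ with $F\circ\Psi_1=0$. Thus $(\Psi_s)_{s\in[0,1]}$ is a deformation retraction of $Q$ onto~$Z$, and $d(u,\Psi_1(u))\leq F(u)/c$.

Finally, by \eqref{distance} the preimage of a compact set under $D$ is a closed set lying within bounded distance of~$Z$. It is compact if $Z$ is.
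\end{proof}

\section{Properness under deformation}\label{deform}

Let $G,H,\Gamma$ be as in Theorem~\ref{main}. The group $\Gamma\times H$ acts properly and cocompactly on $Q=G$ by left and right multiplication. We fix an invariant metric and a compact set $\CC$ as in Section~\ref{flow}; they do not depend on~$\varphi$. We prove the following uniform version of Theorem~\ref{main}.

\begin{prop}\label{uniform}
There exist a neighborhood $\UU\subset\Hom(\Gamma,G)$ of the inclusion and, for each $\varphi\in\UU$, a diffeomorphism $D_\varphi:G\to G$ satisfying \eqref{equiv}, such that $\bigcup_{\varphi\in\UU}D_\varphi^{-1}(B)$ is relatively compact for every compact $B\subset G$.
\end{prop}

\subsection{Deforming the developing map}

We first need a form of the Ehresmann--Thurston principle (see~\cite{BG}). We include a proof which allows $\Gamma$ to have torsion.

\begin{lem}\label{ET}
For $\varphi$ near the inclusion, there is a smooth map $\beta_\varphi:G/H\to G$ with
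\begin{equation}\label{beta}
\beta_\varphi(\gamma y)=\varphi(\gamma)\,\beta_\varphi(y)\,\gamma^{-1}\qquad(\gamma\in\Gamma,\ y\in G/H).
\end{equation}
As $\varphi$ tends to the inclusion, $\beta_\varphi$ tends to the constant map $1$ in the $C^1$ topology on compact sets.
\end{lem}

\begin{proof}
By properness and cocompactness, there is a compactly supported smooth function $\psi$ on $G/H$ with $\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}y)=1$ for all~$y$. The locally finite sum
$$A_\varphi(y)=\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}y)\,\varphi(\gamma)\gamma^{-1}\ \in\M_N(\R)$$
has all the required properties, except that it need not take values in~$G$. We project it to $G$ as follows.

The form $\tr(XY)$ is nondegenerate on~$\g$, since $\g$ is stable under transposition. The orthogonal projection $\pr:\M_N(\R)\to\g$ for this form commutes with conjugation by~$G$. Consider the equation
\begin{equation}\label{implicit}
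\pr(b^{-1}A-1)=0\qquad(b\in G,\ A\in\M_N(\R)).
\end{equation}
Its set of solutions is invariant under $(b,A)\mapsto(g_1bg_2,g_1Ag_2)$ for $g_1,g_2\in G$. At $(1,1)$, the derivative of the left-hand side with respect to $b$ is $-\mathrm{id}_\g$. By the implicit function theorem, there are open neighborhoods $V\subset G$ and $W\subset\M_N(\R)$ of $1$ such that, for $A\in W$, equation \eqref{implicit} has a unique solution $b=\kappa(A)$ in~$V$. The map $\kappa$ is smooth and $\kappa(1)=1$.

Choose a relatively compact open set $O\subset G/H$ with $\Gamma O=G/H$. The set $S=\{s\in\Gamma:sO\cap O\neq\emptyset\}$ is finite. For $\varphi$ near the inclusion we have $A_\varphi(O)\subset W$, and the map $\beta_\varphi=\kappa\circ A_\varphi$ on $O$ satisfies $\varphi(s)\beta_\varphi(O)s^{-1}\subset V$ for all $s\in S$.

If $y$ and $sy$ both lie in~$O$, then $\varphi(s)\beta_\varphi(y)s^{-1}$ is a solution in $V$ of \eqref{implicit} for $A=A_\varphi(sy)$. By uniqueness it equals $\beta_\varphi(sy)$. Hence \eqref{beta} extends $\beta_\varphi$ consistently to a smooth map on $G/H$. The $C^1$ convergence holds on~$O$, and therefore on any finite union of translates of~$O$.
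\end{proof}

\subsection{The connectedness argument}

\begin{proof}[Proof of Proposition~\ref{uniform}]
Set $D_\varphi(g)=\beta_\varphi(gH)\,g$. This map satisfies \eqref{equiv}, and tends to $\mathrm{id}_G$ in the $C^1$ topology on compact sets as $\varphi$ tends to the inclusion.

Let $c=c(\mathrm{id}_G)/2$, and choose $\eta>0$ such that $d(g,K)<\eta$ implies $r(g)<1$. Take $\UU$ so small that for all $\varphi\in\UU$:
\begin{itemize}
\item[(a)] the form $\omega_\varphi=D_\varphi^{-1}dD_\varphi$ satisfies $\Vert\omega_\varphi(v)\Vert\geq c\,|v|$ for all vectors $v$ tangent to $G$ at points of $\CC$;
\item[(b)] $r\circ D_\varphi>0$ on the compact set $\{r=1\}$;
\item[(c)] $r\circ D_\varphi<c\,\eta$ on $K$;
\item[(d)] the restriction of $D_\varphi$ to $K$ is homotopic to the inclusion $K\hookrightarrow G$.
\end{itemize}
By (a) and equivariance, $D_\varphi$ is a $\varphi$-developing map with $c(D_\varphi)\geq c$. Let $Z_\varphi=D_\varphi^{-1}(K)$.

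Let $G'$ be a connected component of~$G$. By Proposition~\ref{retract}, the set $Z_\varphi\cap G'$ is a retract of~$G'$, hence is connected. The component $G'$ contains a point of~$K$, which by (c) and \eqref{distance} lies at distance less than $\eta$ from~$Z_\varphi$. Thus $Z_\varphi\cap G'$ meets $\{r<1\}$. By (b) it does not meet $\{r=1\}$. We conclude that
$$Z_\varphi\subset\{r<1\}.$$
By \eqref{distance}, for any $R\geq0$ the set $D_\varphi^{-1}(\{r\leq R\})$ lies in the closed $(R/c)$-neighborhood of $\{r\leq1\}$. This is a compact set independent of $\varphi\in\UU$.

In particular $D_\varphi$ is a proper local diffeomorphism, so it maps each component of $G$ onto a component by a covering. The inclusion $K\hookrightarrow G$ is a homotopy equivalence, so by (d) the map $D_\varphi$ is one too. It is therefore a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
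Let $\varphi\in\UU$. By \eqref{equiv} we have $\varphi(\gamma)=D_\varphi(\gamma)\,(D_\varphi(1))^{-1}$ for all $\gamma\in\Gamma$. As $D_\varphi$ is a homeomorphism of~$G$, this gives~(1). The diffeomorphism $D_\varphi$ commutes with right multiplication by~$H$, so it induces a diffeomorphism $f_\varphi$ of $G/H$ as in~(3). Assertion (2) follows from (1) and~(3).
\end{proof}

\section{Cartan projection and uniform sharpness}\label{cartan}

In this section we prove Theorem~\ref{sharp}. We keep the notation of Section~\ref{deform}, with $G$ connected, and set $r_0=1+\max_\CC r$. We use two lemmas.

\begin{lem}\label{finite}
For every $R\geq0$, the following set is finite:
$$S_R=\{\gamma\in\Gamma\ :\ \delta(\varphi(\gamma))\leq R\ \text{ for some }\varphi\in\UU\}.$$
\end{lem}

\begin{proof}
By Proposition~\ref{uniform}, some compact set $B\subset G$ contains $D_\varphi^{-1}(\{r\leq R\})$ for all $\varphi\in\UU$. Suppose $\delta(\varphi(\gamma))\leq R$. By Lemma~\ref{split}, we have $\varphi(\gamma)=g_1hk^{-1}$ with $r(g_1)\leq R$, $h\in H$ and $k\in K$. Then $\gamma\,D_\varphi^{-1}(k)\,h^{-1}=D_\varphi^{-1}(g_1)$ by \eqref{equiv}. Thus $\gamma$ belongs to $\Gamma\cap BHB^{-1}$, which is finite because $\Gamma$ acts properly on $G/H$.
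\end{proof}

For $R>r_0$, let $T_R=\{s\in\Gamma:\delta(s)\leq R+r_0\}$. This is a subset of $S_{R+r_0}$, hence is finite. Therefore
$$\UU'_R=\{\varphi\in\UU\ :\ r(\varphi(s)^{-1}s)\leq1\ \text{ for all }s\in T_R\}$$
is a neighborhood of the inclusion.

\begin{lem}\label{descent}
Let $\varphi\in\UU'_R$ and $g\in G$ with $\delta(g)\geq R$. There exists $s\in T_R$ such that
$$\delta(\varphi(s)^{-1}g)\leq\delta(g)-(R-r_0).$$
\end{lem}

\begin{proof}
By Lemma~\ref{split}, we have $g=g_1hg_2$ with $h\in H$, $r(g_1)=R$ and $r(g_2)=\delta(g)-R$. Write $g_1=sxh'$ with $s\in\Gamma$, $x\in\CC$ and $h'\in H$. Then $s=g_1h'^{-1}x^{-1}$ belongs to $T_R$ by \eqref{upper}. Moreover,
$$\varphi(s)^{-1}g=(\varphi(s)^{-1}sx)\,(h'h)\,g_2$$
and $r(\varphi(s)^{-1}sx)\leq r_0$. We conclude by applying \eqref{upper} again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Choose $R>r_0$ such that
$$\frac{R-r_0}{R+r_0+C}\geq1-\varepsilon,$$
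and set $\UU_\varepsilon=\UU'_R$ and $C_\varepsilon=\max_{S_R}\ell$. Let $\varphi\in\UU_\varepsilon$ and $\gamma\in\Gamma$. Starting from $g=\varphi(\gamma)$, apply Lemma~\ref{descent} until the value of $\delta$ drops below~$R$. We obtain $\gamma=s_1\cdots s_n\gamma_0$ with $s_i\in T_R$, $\gamma_0\in S_R$ and $n\,(R-r_0)\leq\delta(\varphi(\gamma))$. Since $\ell(s_i)\leq\delta(s_i)+C\leq R+r_0+C$, subadditivity gives
$$\ell(\gamma)\leq\frac{R+r_0+C}{R-r_0}\;\delta(\varphi(\gamma))+C_\varepsilon .$$
This implies the required inequality.
\end{proof}

\begin{rema}\label{pointwise}
The estimate $\Vert\mu(\varphi(\gamma))-\mu(\gamma)\Vert\leq\varepsilon\Vert\mu(\gamma)\Vert+C_\varepsilon$ of \cite[Th.~1.4]{Ka2} does not extend to all compact quotients. Let $G=\SL_2(\R)\times\SL_2(\R)$, let $H$ be the diagonal, and let $\Gamma_0$ be a torsion-free uniform lattice of $\SL_2(\R)$. Choose a surjection of $\Gamma_0$ onto a free group of rank two, and lifts $a,b\in\Gamma_0$ of its generators. Let $\rho_{t,\theta}:\Gamma_0\to\SL_2(\R)$ factor through this surjection, with
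$$\rho_{t,\theta}(a)=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad\rho_{t,\theta}(b)=\begin{pmatrix}1&\theta\\0&1\end{pmatrix}.$$
For a small fixed $t>0$, the graph $\Gamma$ of $\rho_{t,0}$ acts properly and cocompactly on $G/H$, by Theorem~\ref{main} applied to $\Gamma_0\times\{1\}$. Deform $\Gamma$ by varying~$\theta$. The element $\gamma_n=(a^nba^{-n},1)\in\Gamma$ satisfies $\Vert\mu(\gamma_n)\Vert=O(n)$. After deformation, its second component is unipotent with upper right entry $\theta e^{2nt}$. Its Cartan projection thus moves by at least $nt$ for large~$n$, however small $\theta\neq0$ is.
\end{rema}

\section{Application to the completeness of closed $(G,G/H)$-manifolds}\label{appl}

We now work in the setting of Subsection~\ref{introcomplete}. Let $M'\to M$ be any connected Galois cover such that $\hol$ factors through a homomorphism $\varphi$ defined on the deck group~$\Gamma$. The developing map descends to $\dev:M'\to G/H$. When $M'=\widehat M$, the group $\Gamma$ is the holonomy group with the discrete topology, and $\varphi$ is the inclusion.

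Consider the principal $H$-bundle
$$Q=\{(m,g)\in M'\times G\ :\ \dev(m)=gH\}$$
over~$M'$. It is connected because $H$ is. The formula $\gamma(m,g)h^{-1}=(\gamma m,\varphi(\gamma)gh^{-1})$ defines a free and proper action of $\Gamma\times H$ on~$Q$, with quotient~$M$. The map $D(m,g)=g$ is a $\varphi$-developing map. By Proposition~\ref{retract}, the set $Z=D^{-1}(K)$ is a connected manifold of dimension $\dim K$, homotopy equivalent to~$Q$.

\subsection{A homological criterion}

\begin{prop}\label{homology}
We have $\HH_i(M';\F_2)=0$ for $i>q$. Moreover, the following are equivalent:
\begin{itemize}
\item[(i)] $\dev:M'\to G/H$ is a finite covering;
\item[(ii)] $Z$ is compact;
\item[(iii)] $\HH_q(M';\F_2)\neq0$.
\end{itemize}
\end{prop}

\begin{proof}
Since $Z$ is closed in $\dev^{-1}(KH/H)\times K$, (i) implies~(ii). Conversely, if $Z$ is compact then $D$ is proper by Proposition~\ref{retract}. For compact $B\subset G$, the set $\dev^{-1}(BH/H)$ is the image of $D^{-1}(B)$ in~$M'$. Hence $\dev$ is a proper local diffeomorphism to a connected manifold, that is, a finite covering.

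Take homology with coefficients in~$\F_2$, and let $n$ be the largest integer with $\HH_n(M')\neq0$. As $H$ is connected, the Serre spectral sequence of $Q\to M'$ has $E^2_{ij}=\HH_i(M')\otimes\HH_j(H)$. The group $H$ is homotopy equivalent to the closed manifold~$K_H$. Thus $E^2_{ij}$ vanishes if $i>n$ or $j>\dim K_H$, and the corner term $E^2_{n,\dim K_H}$ is nonzero and survives.

The top nonzero degree of $\HH_*(Q)=\HH_*(Z)$ is therefore $n+\dim K_H$. Since $Z$ is a connected manifold of dimension $q+\dim K_H$, we get $n\leq q$, with equality if and only if $Z$ is compact.
\end{proof}

\subsection{A degree argument}

\begin{lem}\label{degree}
Suppose that for some $y\in\dev(M')$, the map $\gamma\mapsto\varphi(\gamma)y$ from $\Gamma$ to $G/H$ is proper. Then $Z$ is compact.
\end{lem}

\begin{proof}
We construct a proper map $Q\to G$ of nonzero degree. Write $y=g_0H$, so that $g_0\in D(Q)$.

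There is a smooth map $\sigma:Q\to G/K$ with $\sigma(\gamma uh^{-1})=h\,\sigma(u)$. Indeed, such a map is a section of a bundle over $M$ with contractible fiber $G/K$. Let $b(u)$ be the unique element of $\exp\p$ with $b(u)K=\sigma(u)$, and define a smooth map $\iota:Q\to G$ by
$$\iota(u)=b(u)^{-1}\,g_0^{-1}D(u)\,b(u).$$

We claim that $\iota$ is proper. Let $\CC\subset Q$ be compact with $\Gamma\CC H=Q$, and write $u=\gamma u_0h^{-1}$ with $u_0\in\CC$. Then $b(u)=h\,b(u_0)\,k$ for some $k\in K$, and
$$\iota(u)=k^{-1}b(u_0)^{-1}\,\big(\varphi(\gamma)^{-1}g_0h\big)^{-1}\,D(u_0)\,b(u_0)\,k .$$
If $\iota(u)$ stays in a compact set, then so does $\varphi(\gamma)^{-1}g_0h$, and hence so does $\varphi(\gamma)^{-1}y$. By assumption this leaves finitely many possibilities for~$\gamma$. Then $h$ stays in a compact subset of~$H$, which proves the claim.

Choose an orientation of~$\g$. It orients $G$ by left translation, and $Q$ by means of $\omega=D^{-1}dD$. The fiber $\iota^{-1}(1)=D^{-1}(g_0)$ is nonempty. At a point $u$ of this fiber, the two terms involving the derivative of $b$ cancel, so
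$$d\iota_u=\Ad(b(u)^{-1})\circ\omega_u .$$
This is an isomorphism, and it preserves orientation because $G$ is connected. Thus $\deg\iota\geq1$.

Since $G$ is homotopy equivalent to~$K$, Poincar\'e duality provides closed forms $\alpha,\alpha'$ on~$G$, with $\alpha$ of degree $\dim K$ and $\alpha'$ compactly supported, such that $\int_G\alpha\wedge\alpha'=1$. Then $\iota^*\alpha'$ is compactly supported and
$$\int_Q\iota^*\alpha\wedge\iota^*\alpha'=\deg\iota\neq0 .$$
By Stokes' formula, $\iota^*\alpha$ is not exact. Hence $\HH^{\dim K}(Z;\R)=\HH^{\dim K}(Q;\R)\neq0$, and the connected manifold $Z$ is compact.
\end{proof}

\subsection{Proofs of Theorem~\ref{complete} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{complete}]
Take $M'=\widehat M$. Proposition~\ref{homology} shows that (1) and (2) are equivalent. Together with Lemma~\ref{degree}, it shows that (4) implies~(1).

Assume (1). The map $\dev$ is equivariant, proper and surjective, so $\Gamma$ acts properly discontinuously and cocompactly on $G/H$. In particular $\Gamma$ is discrete in~$G$, and (4) and (5) hold. Condition (3) follows from the classical fact that a discrete subgroup acting properly and cocompactly on $G/H$ has virtual cohomological dimension $\dim(G/K)-\dim(H/K_H)=p$. See \cite[Cor.~5.5]{Ko0} for reductive~$H$, and \cite[\S1.6]{KT} for all closed connected~$H$.

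Assume (3). By Selberg's lemma~\cite{Sel}, the finitely generated linear group $\Gamma$ has a torsion-free subgroup $\Gamma'$ of finite index; its cohomological dimension is at most~$p$. Consider the Cartan--Leray spectral sequence
$$E^2_{ij}=\HH_i\big(\Gamma';\HH_j(\widehat M;\F_2)\big)\ \Longrightarrow\ \HH_{i+j}(\Gamma'\backslash\widehat M;\F_2).$$
Its terms vanish for $i>p$, and also for $j>q$ by Proposition~\ref{homology}. As $\Gamma'\backslash\widehat M$ is a closed manifold of dimension $p+q$, we must have $E^2_{pq}\neq0$. This gives~(2).

Finally, assume (5), with $H$ unimodular. Then $G/H$ carries a $G$-invariant smooth measure~$\nu$, which pulls back to a $\Gamma$-invariant measure $\hat\nu$ on~$\widehat M$. The cardinality of the fibers of $\dev$ is a lower semicontinuous $\Gamma$-invariant function on $G/H$. For some integer $n\geq1$, the Borel set $E$ where it equals $n$ has positive measure. Let $\mathcal F$ be a Borel fundamental domain for $\Gamma$ in $\dev^{-1}(E)$, so that $\hat\nu(\mathcal F)>0$. For compact $B\subset G/H$, unfolding gives
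$$\int_{\mathcal F}\#\{\gamma\in\Gamma:\gamma\dev(m)\in B\}\,d\hat\nu(m)=\hat\nu\big(\dev^{-1}(E\cap B)\big)=n\,\nu(E\cap B)<\infty .$$
Exhausting $G/H$ by a sequence of compact sets, we see that $y=\dev(m)$ satisfies (4) for almost every $m\in\mathcal F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{homotopy}]
Since $\pi_1(G/H)$ is finite, a structure on $M$ is complete if and only if $\dev:\widetilde M\to G/H$ is a finite covering. By Proposition~\ref{homology} with $M'=\widetilde M$, this amounts to $\HH_q(\widetilde M;\F_2)\neq0$, which depends only on the homotopy type of~$M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{kleinian}]
Let $\Omega_0$ be a connected component of~$\Omega$. Its stabilizer in the given discrete group acts properly discontinuously and cocompactly on it, hence is finitely generated. By Selberg's lemma, this stabilizer has a torsion-free subgroup $\Gamma$ of finite index. The closed manifold $\Gamma\backslash\Omega_0$ carries a $(G,G/H)$-structure whose holonomy cover is $\Omega_0$ and whose developing map is the inclusion. Condition (5) of Theorem~\ref{complete} holds, so the inclusion is a covering and $\Omega_0=G/H$.
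\end{proof}

\begin{thebibliography}{GGKW}

\bibitem[Ben]{Ben}
\textsc{Y. Benoist}, \textit{Actions propres sur les espaces homog\`enes r\'eductifs}, Ann. of Math. 144 (1996), p.~315--347.

\bibitem[BG]{BG}
\textsc{N. Bergeron, T. Gelander}, \textit{A note on local rigidity}, Geom. Dedicata 107 (2004), p.~111--131.

\bibitem[Ghy]{Ghy}
\textsc{\'E. Ghys}, \textit{D\'eformations des structures complexes sur les espaces homog\`enes de $\SL(2,\C)$}, J. Reine Angew. Math. 468 (1995), p.~113--138.

\bibitem[Gol]{Gol}
\textsc{W. M. Goldman}, \textit{Nonstandard Lorentz space forms}, J. Differential Geom. 21 (1985), p.~301--308.

\bibitem[GGKW]{GGKW}
\textsc{F. Gu\'eritaud, O. Guichard, F. Kassel, A. Wienhard}, \textit{Anosov representations and proper actions}, Geom. Topol. 21 (2017), p.~485--584.

\bibitem[GK]{GK}
\textsc{F. Gu\'eritaud, F. Kassel}, \textit{Maximally stretched laminations on geometrically finite hyperbolic manifolds}, Geom. Topol. 21 (2017), p.~693--840.

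\bibitem[KK]{KK}
\textsc{K. Kannaka, T. Kobayashi}, \textit{Zariski-dense deformations of standard discontinuous groups for pseudo-Riemannian homogeneous spaces}, arXiv:2507.03476.

\bibitem[Ka1]{Ka1}
\textsc{F. Kassel}, \textit{Proper actions on corank-one reductive homogeneous spaces}, J. Lie Theory 18 (2008), p.~961--978.

\bibitem[Ka2]{Ka2}
\textsc{F. Kassel}, \textit{Deformation of proper actions on reductive homogeneous spaces}, Math. Ann. 353 (2012), p.~599--632; arXiv:0911.4247.

\bibitem[KT]{KT}
\textsc{F. Kassel, N. Tholozan}, \textit{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, arXiv:2410.08179.

\bibitem[Kli]{Kli}
\textsc{B. Klingler}, \textit{Compl\'etude des vari\'et\'es lorentziennes \`a courbure constante}, Math. Ann. 306 (1996), p.~353--370.

\bibitem[Kna]{Kna}
\textsc{A. W. Knapp}, \textit{Representation theory of semisimple groups: an overview based on examples}, Princeton University Press, 1986.

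\bibitem[Ko1]{Ko0}
\textsc{T. Kobayashi}, \textit{Proper action on a homogeneous space of reductive type}, Math. Ann. 285 (1989), p.~249--263.

\bibitem[Ko2]{Ko1}
\textsc{T. Kobayashi}, \textit{Criterion for proper actions on homogeneous spaces of reductive groups}, J. Lie Theory 6 (1996), p.~147--163.

\bibitem[Ko3]{Ko2}
\textsc{T. Kobayashi}, \textit{Deformation of compact Clifford--Klein forms of indefinite-Riemannian homogeneous manifolds}, Math. Ann. 310 (1998), p.~395--409.

\bibitem[Pal]{Pal}
\textsc{R. S. Palais}, \textit{On the existence of slices for actions of non-compact Lie groups}, Ann. of Math. 73 (1961), p.~295--323.

\bibitem[Sel]{Sel}
\textsc{A. Selberg}, \textit{On discontinuous groups in higher-dimensional symmetric spaces}, in \textit{Collected papers}, vol.~1, p.~475--492, Springer-Verlag, 1989.

\bibitem[Tho]{Tho}
\textsc{N. Tholozan}, \textit{Sur la compl\'etude de certaines vari\'et\'es pseudo-riemanniennes localement sym\'etriques}, Ann. Inst. Fourier 65 (2015), p.~1921--1952; arXiv:1307.3315.

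\end{thebibliography}
\end{document}
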